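# Automorphism groups of Kähler–Einstein Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the converse of Matsushima's theorem: every complex reductive group, connected or not, is the full automorphism group of a Fano manifold carrying a Kähler–Einstein metric. We also prove that every compact Lie group is the full isometry group of a closed simply connected Einstein manifold of positive scalar curvature. Both results come from a construction which reproduces the orbit structure of an arbitrary representation of a reductive group in a family of K-semistable Fano manifolds.

## 1. Introduction

A 'Fano variety' below is a normal complex projective variety with klt singularities and ample anticanonical divisor, and a 'Fano manifold' is a smooth one. Algebraic groups are linear. A group is called reductive if its identity component is reductive.

Kac [Ka] asked whether the automorphism group of a finite dimensional simple algebra must be reductive. Popov [Po] showed that it need not be. Gordeev and Popov [GP] then proved that simplicity imposes no restriction at all: every algebraic group occurs, and so is the stabilizer of a tensor with three indices. Milne [Mi] extended their realization theorem to group schemes. In geometry, Brion [Br] realized every connected algebraic group as the identity component of the automorphism group of a projective variety. Florence [Fl] realized every linear algebraic group as the full automorphism group of a blow-up of a projective space.

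There is a classical hypothesis which does force reductivity. Let $\mathcal E$ be the class of groups $\operatorname{Aut}(X)$, where $X$ ranges over the Fano manifolds admitting a Kähler–Einstein metric. Matsushima [Ma] proved in 1957 that all groups in $\mathcal E$ are reductive; see [ABHX] for the algebraic form of this theorem. Members of $\mathcal E$ are supplied by flag manifolds, by toric and spherical manifolds [De], and by the classification in low dimension (cf. [CPS]). To our knowledge it has remained unknown whether reductivity is the only restriction. The constructions of [Br] and [Fl] control neither the anticanonical class nor the existence of a metric.

Our main result determines $\mathcal E$.

**Theorem 1.** *For every complex reductive group $G$ there is a Fano manifold $X$ which admits a Kähler–Einstein metric and satisfies $\operatorname{Aut}(X)\cong G$. One can choose $X$ rational and of Picard number $2$.*

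Thus $\mathcal E$ is exactly the class of reductive groups. The proof works over every field of characteristic zero, and it settles the same question for each of the three notions of K-stability.

**Corollary.** *Let $J$ be an algebraic group over a field $k$ of characteristic zero. Then $J$ is $k$-isomorphic to the automorphism group of a smooth Fano $k$-variety which is geometrically K-semistable. This variety can be chosen geometrically K-polystable if and only if $J$ is reductive, and geometrically K-stable if and only if $J$ is finite.*

There is also a purely Riemannian consequence. Every compact Lie group is the isometry group of some closed Riemannian manifold [SZ] (see also [BD]), but that construction gives no control of the curvature. Every finite group is the isometry group of a closed hyperbolic manifold [BL]. Negative Ricci curvature excludes groups of positive dimension, and zero Ricci curvature excludes those with nonabelian identity component. Positive Einstein metrics exclude nothing:

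**Theorem 2.** *Every compact Lie group is isomorphic to the full isometry group of a closed simply connected Einstein manifold of positive scalar curvature.*

The small deformations of a Kähler–Einstein Fano manifold are governed by a representation of its automorphism group [Sz]. The best known instance is the Mukai–Umemura threefold [T1]. Theorem 1 is the case $V=0$ of the next statement, which says that every representation takes part in such a picture.

**Theorem 3.** *Let $k$ be a subfield of $\mathbb C$, let $G$ be a reductive $k$-group, and let $V$ be a $G$-module defined over $k$. There are a $G$-equivariant projective family $\{X(v)\}_{v\in V}$ defined over $k$ and a $G$-stable neighborhood $O$ of $0$ in the classical topology of $V$ such that the family is smooth over $O$ and, for all $v,v'\in O$:*

(i) *$X(v)$ is a K-semistable rational Fano manifold of Picard number $2$;*

(ii) *the isomorphisms $X(v)\to X(v')$ are precisely the elements $g\in G$ with $gv=v'$; in particular $\operatorname{Aut}(X(v))=G_v$;*

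(iii) *$X(v)$ admits a Kähler–Einstein metric if and only if the orbit $Gv$ is closed.*

As in [GP], we realize $G$ as the stabilizer of a tensor with three indices. Here the tensor must also have no zero divisors, have a closed orbit, and be close to the tensor of matrix multiplication. The first condition makes an associated variety smooth. The other two make it K-polystable, because matrix multiplication itself defines a singular K-polystable variety. The dimensions obtained are very large, and we do not try to reduce them.

Section 2 introduces the varieties attached to tensors. Section 3 proves K-polystability for matrix multiplication, and Section 4 passes to nearby tensors. Section 5 constructs tensors with a prescribed stabilizer. The theorems are proved in Section 6.

*Notation, terminology and conventions.*

- Modules are finite dimensional and algebraic. $G_v$ is the stabilizer of $v$, and $V^G$ is the fixed subspace. $\mathbb P(E)$ is the space of lines in $E$.
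- A *saturated* neighborhood of $0$ in a module $V$ over a reductive group $G$ is the preimage of a classical open neighborhood of the image of $0$ in $V/\!/G$. Every $G$-stable Zariski neighborhood of $0$ contains a saturated one.
- For a divisorial valuation $\nu$ on a Fano variety $X$, $A(\nu)$ is the log discrepancy. $S(\nu)$ is the limit, as $n\to\infty$, of $1/n$ times the mean of $\nu$ over a basis of $H^0(X,-nK_X)$ compatible with the filtration by $\nu$.

We use the following facts on K-stability; [Xu] is a general reference.

**(K1)** A Fano manifold admits a Kähler–Einstein metric if and only if it is K-polystable [CDS], [T2], [Be].

**(K2)** Let a reductive group act on a Fano variety $X$. If $A(\nu)>S(\nu)$ for every invariant divisorial valuation $\nu$, then $X$ is K-polystable [Zh, Theorem 1.1 and Corollary 4.14].

**(K3)** K-semistability is open in families [BLX]. The K-semistable Fano varieties of given dimension and volume form an algebraic stack of finite type, which has a good moduli space [ABHX]. The map $\pi$ to this space is closed. Each fiber of $\pi$ has a unique closed point, and this point lies in the closure of every point of the fiber [Al]. The closed points are the K-polystable varieties.

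**(K4)** A K-semistable Fano variety has a special test configuration with K-polystable central fiber. It is K-polystable if and only if every K-semistable central fiber of a special test configuration is isomorphic to it [LWX].

We also use two consequences of Luna's slice theorem [Lu]. In both, $L$ is a reductive group.

**(L1)** Let $L$ act on a smooth affine variety $Y$, and let $y\in Y$ have closed orbit and stabilizer $J$. Let $\psi$ be a $J$-equivariant morphism to $Y$ from a stable Zariski neighborhood of $0$ in a $J$-module $N$. Suppose that $\psi(0)=y$ and that $d\psi$ maps $N$ isomorphically onto a complement of $T_y(Ly)$. Then there is a saturated neighborhood of $0$ such that, for $t,t'$ in it and $g\in L$:

- $g\psi(t)=\psi(t')$ if and only if $g\in J$ and $gt=t'$;
- $L\psi(t)$ is closed if and only if $Jt$ is closed.

**(L2)** If $J\subseteq L$ is reductive and $Y$ is an $L$-module, then the points of $Y^J$ with closed $L$-orbit and stabilizer $J$ form a Zariski open subset of $Y^J$.

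## 2. Varieties attached to bilinear maps

Fix vector spaces $E,F$ of different dimensions and an integer $b$ with $1\le b\le\min(\dim E,\dim F)-2$. Put $\Gamma:=\mathrm{PGL}(E)\times\mathrm{PGL}(F)$. Let $\mathrm{Gr}$ be the Grassmannian of $b$-dimensional subspaces of $E^*\otimes F^*$.

*Variety $X_B$.* For $B\in\mathrm{Gr}$, let $X_B\subset\mathbb P(E)\times\mathbb P(F)$ be the zero scheme of the bilinear forms in $B$. Call $B$ *regular* if $X_B$ has codimension $b$. In that case $X_B$ is Gorenstein, and its anticanonical bundle
$$\mathcal O(\dim E-b,\ \dim F-b)\tag{2.1}$$
is ample.

Let $p,q\in\{0,1\}$ and $1\le i\le b$. The bundle $\mathcal O(p-i,q-i)$ on $\mathbb P(E)\times\mathbb P(F)$ is acyclic unless $p=q=i=1$. So for regular $B$ the Koszul complex gives
$$\begin{gathered}H^j(X_B,\mathcal O(p,q))=0\quad(j>0),\\ H^0(\mathcal O(1,0))=E^*,\quad H^0(\mathcal O(0,1))=F^*,\quad H^0(\mathcal O(1,1))=(E^*\otimes F^*)/B.\end{gathered}\tag{2.2}$$

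Call $B$ *nondegenerate* if $\alpha(x,\cdot)\ne0$ for all nonzero $\alpha\in B$ and $x\in E$. This is a Zariski open, $\Gamma$-stable condition. It says that $X_B\to\mathbb P(E)$ is the projectivization of a vector bundle of rank $\dim F-b$. (These bundles are dual to Steiner bundles; cf. [AO].) Hence $B$ is then regular, and $X_B$ is a simply connected rational Fano manifold with Picard group $\mathbb Z^2$.

**Lemma 1.** *Let $B$ be nondegenerate and $B'$ regular. Every isomorphism $X_B\to X_{B'}$ is induced by a unique $\gamma\in\Gamma$, and $\gamma B=B'$.*

*Proof.* On either variety, all fibers of the two projections are linear spaces of positive dimension. So $\mathcal O(1,0)$ and $\mathcal O(0,1)$ are nef and not ample, and each has degree $1$ on a line on which the other is trivial. As the Picard group is $\mathbb Z^2$, they are the primitive generators of the two rays of the nef cone. By (2.2) they have different numbers of sections. Hence an isomorphism respects each of them, and it induces automorphisms of $E^*$ and $F^*$ which are unique up to scalars. By (2.2), $B$ and $B'$ are the kernels of multiplication of sections. ∎

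**Lemma 2.** *Let $\mathcal X\to T$ be a flat projective family over a scheme of finite type. Suppose that its fiber at $t_0$ is $X_B$ with $B$ regular. Then, over an étale neighborhood of $t_0$, the family is induced by a morphism to $\mathrm{Gr}$ which sends $t_0$ to $B$.*

*Proof.* Since $H^2(X_B,\mathcal O)=0$, the bundles $\mathcal O(1,0)$ and $\mathcal O(0,1)$ extend to line bundles $\mathcal L_1,\mathcal L_2$ over an étale neighborhood $T'$. We shrink $T'$ whenever necessary.

By (2.2), the direct images of $\mathcal L_1$, $\mathcal L_2$ and $\mathcal L_1\otimes\mathcal L_2$ are free and commute with base change. Trivializing the first two gives a morphism $\mathcal X_{T'}\to\mathbb P(E)\times\mathbb P(F)\times T'$. It is a closed embedding, because it is one on the fiber at $t_0$.

The kernel of multiplication of sections is a subbundle of rank $b$ of $E^*\otimes F^*\otimes\mathcal O_{T'}$. Its zero scheme contains $\mathcal X_{T'}$ and has the same fiber at $t_0$. By flatness of $\mathcal X_{T'}$ and Nakayama's lemma, the two schemes coincide. ∎

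## 3. The variety of complexes

Let $W,U,M$ be vector spaces of dimensions $w,u,m$, where
$$2\le w<u,\qquad m\ge u^5.\tag{3.1}$$
Put $E:=\operatorname{Hom}(M,W)$, $F:=\operatorname{Hom}(U,M)$ and $b:=wu$. Let $B_0\in\mathrm{Gr}$ be spanned by the entries of the product $xy$, where $x\in E$ and $y\in F$. Put $X_0:=X_{B_0}$. The group
$$H:=\mathrm{PGL}(W)\times\mathrm{PGL}(U)\times\mathrm{PGL}(M)$$
is a subgroup of $\Gamma$ and preserves $X_0$.

**Proposition 1.** *$X_0$ is a K-polystable Fano variety.*

The variety $X_0$ is spherical, and the inequality of Lemma 6 below is an instance of Delcroix's barycenter condition [De]. We make the reduction to this inequality directly.

*The coordinate ring.* Let $Z\subset E\times F$ be the affine scheme $xy=0$. The next lemma is classical [Ke1], [DS]; we recall the argument.

**Lemma 3.** *$Z$ is a normal irreducible complete intersection of codimension $wu$, and*
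$$\mathbb C[Z]=\bigoplus_{\lambda,\mu}\mathsf S_\lambda W^*\otimes\mathsf S_\mu U\otimes M_{\lambda,\mu}.\tag{3.2}$$
*Here $\lambda,\mu$ run over the partitions with at most $w$, resp. $u$, parts, and $\mathsf S$ denotes Schur functors. $M_{\lambda,\mu}$ is the simple $\mathrm{GL}(M)$-module of highest weight $(\lambda_1,\dots,\lambda_w,0,\dots,0,-\mu_u,\dots,-\mu_1)$.*

*Proof.* The locus in $Z$ where $\operatorname{rk}x=r$ is irreducible of dimension
$$r(w+m-r)+u(m-r)=wm+um-wu-(w-r)(m-u-r).$$
So $Z$ is a complete intersection. It is smooth where $r=w$, and the complement of this locus has codimension at least $2$. Hence $Z$ is normal and irreducible.

Let $\mathcal K$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on the Grassmannian of $w$-dimensional quotients of $M$. The total space of $\operatorname{Hom}(\mathcal Q,W)\oplus\operatorname{Hom}(U,\mathcal K)$ maps properly and birationally onto $Z$. So it has the same regular functions as $Z$, and (3.2) follows from the Cauchy formula and the Borel–Weil theorem. ∎

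Thus $B_0$ is regular and $X_0$ is normal. By (2.1), $-K_{X_0}=\mathcal O(w(m-u),\,u(m-w))$.

Choose bases of $W,U,M$. Let $\Delta_i$ be the minor of $x$ in the first $i$ rows and columns. Let $\Delta'_j$ be the minor of $y$ in the last $j$ rows and the first $j$ columns. These are highest weight vectors for one Borel subgroup. Hence the summand of (3.2) indexed by $(\lambda,\mu)$ contains
$$\prod_{i=1}^w\Delta_i^{\lambda_i-\lambda_{i+1}}\prod_{j=1}^u(\Delta'_j)^{\mu_j-\mu_{j+1}},\qquad \lambda_{w+1}=\mu_{u+1}=0.\tag{3.3}$$

*Log discrepancies.* Let $\nu$ be a divisorial valuation on $X_0$. The $i\times i$ minors of $x$ span a simple module, and so do the $j\times j$ minors of $y$. Therefore, for general bases, each $\Delta_i$ and each $\Delta'_j$ has the least value among the minors of its size. Fix such bases.

The center of $\nu$ then meets the chart $\Delta_1=\Delta'_1=1$. In this chart, $x$ and $y$ are matrices over the valuation ring of $\nu$. Let
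$$0=a_1\le\dots\le a_w,\qquad 0=a'_1\le\dots\le a'_u$$
be the exponents in their Smith normal forms. Then $\nu(\Delta_i)=a_1+\dots+a_i$ and $\nu(\Delta'_j)=a'_1+\dots+a'_j$. Put
$$\kappa_i:=m-u+w+1-2i,\qquad\kappa'_j:=m-w+u+1-2j.$$

**Lemma 4.** *We have $A(\nu)\ge\sum_i\kappa_ia_i+\sum_j\kappa'_ja'_j$. Moreover, $X_0$ is klt.*

*Proof.* Let $y'$ consist of the last $m-w$ rows of $y$. The Jacobian of the equations $xy=0$ with respect to the first $w$ rows of $y$ is $\pm\Delta_w^u$. So on our chart the canonical sheaf is generated by the residue
$$\eta=\Delta_w^{-u}\,dx\wedge dy'.$$
Here $dx$ and $dy'$ are the products of the differentials of all entries other than $\Delta_1$ and $\Delta'_1$.

Take the Gauss decomposition $x=n_-\operatorname{diag}(\pi_1,\dots,\pi_w)\,n_+$. The matrix $n_-$ is lower unitriangular of size $w\times w$, the matrix $n_+$ is upper unitriangular of size $w\times m$, and $\pi_i=\Delta_i/\Delta_{i-1}$. Thus $\pi_1=1$ and $\nu(\pi_i)=a_i$. Each entry of $n_\pm$ is the ratio of an $i\times i$ minor to $\Delta_i$ for some $i$, so it lies in the valuation ring. The change of variables is triangular, with Jacobian $\pm\prod_i\pi_i^{(w-i)+(m-i)}$.

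Apply the same decomposition to the transpose of $y'$, with its columns in reverse order. This gives pivots $\pi'_j$ with $\nu(\pi'_j)=a'_j$, and Jacobian $\pm\prod_j(\pi'_j)^{(u-j)+(m-w-j)}$. Since $\Delta_w=\prod_i\pi_i$, we obtain
$$\eta=\pm\prod_i\pi_i^{\kappa_i}\prod_j(\pi'_j)^{\kappa'_j}\cdot\bigwedge_{i\ge2}\frac{d\pi_i}{\pi_i}\wedge\bigwedge_{j\ge2}\frac{d\pi'_j}{\pi'_j}\wedge\bigwedge_l dz_l ,$$
where all $z_l$ lie in the valuation ring.

The wedge product is a logarithmic form along the divisor of $\nu$, so it has at most a simple pole there. As $A(\nu)=1+\operatorname{ord}_\nu\eta$, the inequality follows.

All $\kappa_i$ and $\kappa'_j$ are positive, so $A(\nu)>0$ if $a_w>0$. If $a_w=0$, the center of $\nu$ meets the smooth locus $\operatorname{rk}x=w$, and again $A(\nu)>0$. ∎

*Expected vanishing orders.* Let $\Pi$ be the polytope defined by
$$\lambda_1\ge\dots\ge\lambda_w\ge0,\quad\sum\lambda_i=w(m-u),\qquad\mu_1\ge\dots\ge\mu_u\ge0,\quad\sum\mu_j=u(m-w).$$
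Let $(\bar\lambda,\bar\mu)$ be its barycenter with respect to the density
$$P=\prod_{i<l}(\lambda_i-\lambda_l)^2\prod_{j<l}(\mu_j-\mu_l)^2\prod_{i,j}(\lambda_i+\mu_j)\Big(\prod_i\lambda_i\prod_j\mu_j\Big)^{m-w-u}.$$

**Lemma 5.** *If $\nu$ is $H$-invariant, then $S(\nu)=\sum_i\bar\lambda_ia_i+\sum_j\bar\mu_ja'_j$.*

*Proof.* For large $n$, the space $H^0(X_0,-nK_{X_0})$ is the sum of the summands of (3.2) with $(\lambda,\mu)\in n\Pi$. These are simple and pairwise nonisomorphic modules over $\mathrm{SL}(W)\times\mathrm{SL}(U)\times\mathrm{SL}(M)$.

The filtration defined by $\nu$ consists of submodules, so each of its terms is a sum of some of these summands. By (3.3), the value of $\nu$ on the summand $(\lambda,\mu)$ is $\sum\lambda_ia_i+\sum\mu_ja'_j$. By Weyl's formula, the dimension of this summand is a polynomial in $(\lambda,\mu)$ whose leading form is a positive multiple of $P$. The claim follows by passing to the limit in Riemann sums. ∎

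**Lemma 6.** *For $1\le r<w$ we have $\sum_{i\le r}\bar\lambda_i>\sum_{i\le r}\kappa_i$. For $1\le r<u$ we have $\sum_{j\le r}\bar\mu_j>\sum_{j\le r}\kappa'_j$.*

*Proof.* We use only $m\ge 2u$, $m\ge w^5$ and $m>w+u$. By (3.1) these inequalities also hold with $w$ and $u$ interchanged, so it is enough to prove the first statement.

Fix $\mu$ with distinct positive entries. Denote by $\mathbb E$ the mean in $\lambda$ with respect to $P$. Put
$$D:=\lambda_1+\dots+\lambda_r-r(m-u),\qquad\text{so that}\qquad wD=\sum_{i\le r<l}(\lambda_i-\lambda_l)\ge\lambda_1-\lambda_w.\tag{3.4}$$
Since $\sum_{i\le r}\kappa_i=r(m-u)+r(w-r)$, it suffices to prove that $\mathbb E D>r(w-r)$.

Let $\varepsilon_i=1$ for $i\le r$ and $\varepsilon_i=0$ otherwise. Put $c:=\sum\varepsilon_i\lambda_i/\sum\lambda_i$. On our polytope,
$$c=\frac rw+\frac D{w(m-u)}.$$
The vector field $\sum_i(\varepsilon_i-c)\lambda_i\partial_i$ annihilates $\sum\lambda_i$. Since $c$ is homogeneous of degree $0$, its divergence is $\sum_i(\varepsilon_i-c)$. The polynomial $P$ vanishes on the boundary of the polytope. So Stokes' theorem gives
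$$\mathbb E\sum_i(\varepsilon_i-c)\theta_i=0,\tag{3.5}$$
where
$$\theta_i:=1+\lambda_i\partial_i\log P=(m-u)+\sum_{l\ne i}\frac{\lambda_i+\lambda_l}{\lambda_i-\lambda_l}+g_i,\qquad g_i:=\sum_j\frac{\lambda_i}{\lambda_i+\mu_j}.$$

Consider the contributions of the three terms of $\theta_i$ to the sum in (3.5). The first contributes $(r-wc)(m-u)=-D$.

By antisymmetry, (3.4), and the inequality $\lambda_1\ge m-u\ge m/2$, the second contributes
$$\sum_{i\le r<l}\frac{\lambda_i+\lambda_l}{\lambda_i-\lambda_l}\ \ge\ \frac{\lambda_1+\lambda_w}{\lambda_1-\lambda_w}\ \ge\ \frac m{2wD}.$$

For the third, note that $u\ge g_1\ge\dots\ge g_w\ge0$. Hence $\sum(\varepsilon_i-r/w)g_i\ge0$, and
$$\sum_i(\varepsilon_i-c)g_i\ \ge\ -\frac{D}{w(m-u)}\cdot wu\ \ge\ -D.$$

Now (3.5) and Jensen's inequality give
$$2\,\mathbb ED\ \ge\ \frac m{2w}\,\mathbb E\frac1D\ \ge\ \frac m{2w\,\mathbb ED}.$$
Thus $(\mathbb ED)^2\ge m/(4w)\ge w^4/4$, whereas $r(w-r)\le w^2/4$. ∎

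*Proof of Proposition 1.* By Lemmas 3 and 4, $X_0$ is a Fano variety. Let $\nu$ be an $H$-invariant divisorial valuation. We have $\sum\bar\lambda_i=\sum\kappa_i$ and $\sum\bar\mu_j=\sum\kappa'_j$. So Lemmas 4 and 5 and summation by parts give
$$A(\nu)-S(\nu)\ \ge\ \sum_{r<w}(a_{r+1}-a_r)\sum_{i\le r}(\bar\lambda_i-\kappa_i)+\sum_{r<u}(a'_{r+1}-a'_r)\sum_{j\le r}(\bar\mu_j-\kappa'_j).$$
By Lemma 6, the right-hand side is positive unless all $a_i$ and $a'_j$ vanish. In that case $S(\nu)=0<A(\nu)$. It remains to apply (K2). ∎

## 4. K-stability and closed orbits

We keep the notation of Section 3. The tensor $t_W\otimes t_U\otimes t_M$ defines the bilinear map $(x,y)\mapsto t_Wx\,t_My\,t_U$. This identifies $\operatorname{End}W\otimes\operatorname{End}U\otimes\operatorname{End}M$ with the space of all bilinear maps $E\times F\to\operatorname{Hom}(U,W)$. Put
$$N:=\mathfrak{sl}(W)\otimes\mathfrak{sl}(U)\otimes\mathfrak{sl}(M),$$
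and for $t=\sum t_W\otimes t_U\otimes t_M\in N$ put
$$\beta_t(x,y):=xy+\sum t_Wx\,t_My\,t_U .$$
Let $B_t$ be the space of the forms $\operatorname{tr}(\varphi\,\beta_t(x,y))$, where $\varphi\in\operatorname{Hom}(W,U)$. It has dimension $b$, since the component of $\beta_t$ in $\operatorname{End}W\otimes\operatorname{End}U\otimes1$ is $\beta_0$. The morphism $N\to\mathrm{Gr}$, $t\mapsto B_t$, is $H$-equivariant.

Put $X_t:=X_{B_t}$. Call $t$ *nondegenerate* if $B_t$ is nondegenerate. This means that
$$\varphi x+\sum t_U\,\varphi\,t_W\,x\,t_M\ne0\quad\text{for all nonzero }\varphi\in\operatorname{Hom}(W,U),\ x\in E.\tag{4.1}$$

The tangent space at $\beta_0$ to the orbit of $\mathrm{GL}(E)\times\mathrm{GL}(F)\times\mathrm{GL}(\operatorname{Hom}(U,W))$ is
$$\operatorname{End}W\otimes1\otimes\operatorname{End}M\;+\;1\otimes\operatorname{End}U\otimes\operatorname{End}M\;+\;\operatorname{End}W\otimes\operatorname{End}U\otimes1.\tag{4.2}$$
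The space $N$ is a complement of (4.2); this does not use (3.1). Consequently the differential of $t\mapsto B_t$ at $0$ maps $N$ isomorphically onto a complement of $T_{B_0}(\Gamma B_0)$.

**Lemma 7.** *The stabilizer of $B_0$ in $\Gamma$ is $H$. There is a $\Gamma$-stable affine open subset $Y\subset\mathrm{Gr}$ containing $\Gamma B_0$ as a closed subset.*

*Proof.* The first statement is essentially due to de Groote [Gr]. Let $(g,g')$ preserve $B_0$. Then it preserves the relation $xy=0$. The space $\{y\mid xy=0\}$ has dimension $u(m-\operatorname{rk}x)$, so $g$ preserves ranks. Similarly $g'$ preserves ranks.

An invertible rank preserving linear map of nonsquare matrices is a product of a left and a right multiplication [MM]. Modulo $H$, we may therefore assume that $g=1$ and $g'(y)=hy$ with $h\in\mathrm{GL}(M)$. Then $xy=0$ implies $xhy=0$. Taking $y$ of rank $1$, we see that $h$ preserves every line. So $h$ is scalar.

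The Plücker vector of $B_0$ is fixed by $\mathrm{SL}(W)\times\mathrm{SL}(U)\times\mathrm{SL}(M)$. This group is irreducible on $E$ and on $F$, so its image lies in no proper parabolic subgroup of $\mathrm{SL}(E)\times\mathrm{SL}(F)$. By Kempf's theorem [Ke2], the orbit of the Plücker vector is closed. Choose a homogeneous invariant of positive degree which does not vanish on it, and let $Y$ be its nonvanishing locus in $\mathrm{Gr}$. ∎

The next argument is of a kind familiar from comparisons of K-moduli with GIT quotients.

**Proposition 2.** *There is a saturated neighborhood $O_N$ of $0$ in the $H$-module $N$ such that, for nondegenerate $t,t'\in O_N$:*

(i) *$X_t$ is K-semistable;*

(ii) *the isomorphisms $X_t\to X_{t'}$ are precisely the elements $h\in H$ with $ht=t'$;*

(iii) *if $Ht$ is closed, then $X_t$ is K-polystable.*

*Proof.* Let $\Omega\subset Y$ be the set of regular $B$ for which $X_B$ is a K-semistable Fano variety. Over the regular locus the $X_B$ form a flat Gorenstein family, and being normal and klt is an open condition in such a family. So $\Omega$ is Zariski open by (K3). It is $\Gamma$-stable, and it contains $B_0$ by Proposition 1.

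Let $\mathcal M$ be the stack in (K3) containing $X_0$. Apply Lemma 2 to an atlas of $\mathcal M$. It shows that the varieties $X_B$ with $B\in\Omega$ form an open subset of $\mathcal M$. Let $\mathcal Z$ be its complement.

The set $\pi(\mathcal Z)$ is closed. It does not contain $\pi(X_0)$: otherwise the closed point $X_0$ would lie in the closure of a point of $\mathcal Z$, and hence in $\mathcal Z$. Therefore
$$\Omega':=\{B\in\Omega\mid\pi(X_B)\notin\pi(\mathcal Z)\}$$
is a $\Gamma$-stable Zariski neighborhood of $B_0$.

Let $B\in\Omega'$ be nondegenerate, with $\Gamma B$ closed in $Y$. We claim that $X_B$ is K-polystable. By (K4), it has a special test configuration with K-polystable central fiber $X'$. Since $\pi(X')=\pi(X_B)$, we have $X'\notin\mathcal Z$. So $X'\cong X_{B'}$ for some $B'\in\Omega$.

By Lemma 2, near its central fiber the test configuration is induced by a morphism from a pointed curve to $\Omega$. The marked point goes to $B'$. By Lemma 1, the other points go to $\Gamma B$. As $\Gamma B$ is closed in $Y$, we get $B'\in\Gamma B$. Thus $X_B\cong X'$, which proves the claim.

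By Lemma 7 and (4.2), we may apply (L1) to the map $t\mapsto B_t$ with values in $Y$. Shrink the resulting neighborhood so that it maps into $\Omega'$. Then (i) is clear, (ii) follows from Lemma 1 and (L1), and (iii) follows from the claim and (L1). ∎

## 5. Tensors with a prescribed stabilizer

**Proposition 3.** *Let $k$, $G$, $V$ be as in Theorem 3, and let $W=\mathbb C^2$ be the trivial $G$-module. There are $G$-modules $U,M$ defined over $k$ and satisfying (3.1), such that $G\to H$ is an embedding, and there is a $k$-rational tensor $t\in N^G$ with the following properties:*

(i) *$t$ is nondegenerate;*

(ii) *$Ht$ is closed and $H_t=G$;*

(iii) *the $G$-module $N/\mathfrak ht$ contains a copy of $V$, where $\mathfrak h=\operatorname{Lie}H$.*

We begin with a criterion for (ii). Let $L$ be a reductive group, $R$ an $L$-module, $G\subseteq L$ a reductive subgroup, and $M$ a $G$-module. The group $L\times\mathrm{PGL}(M)$ acts on $\operatorname{Hom}(R,\mathfrak{sl}(M))$, and we embed $G$ in it diagonally. For $t\in\operatorname{Hom}(R,\mathfrak{sl}(M))$, define a polynomial $\delta(t)\in\mathbb C[R]$ by
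$$\delta(t)(s):=\det(1-t(s)).$$
The map $\delta$ is $L$-equivariant and $\mathrm{PGL}(M)$-invariant.

**Lemma 8.** *Suppose that each of the following conditions is satisfied by some element $t$ of $\operatorname{Hom}_G(R,\mathfrak{sl}(M))$:*

(a) *$\delta(t)$ has closed $L$-orbit and stabilizer $G$;*

(b) *$t(R)$ acts irreducibly on $M$.*

*Then all elements of a dense Zariski open subset of $\operatorname{Hom}_G(R,\mathfrak{sl}(M))$ have closed $(L\times\mathrm{PGL}(M))$-orbit and stabilizer $G$.*

*Proof.* Condition (b) is open, and (a) is open by (L2). Let $t$ satisfy both.

The closed set $\delta^{-1}(L\delta(t))$ is a homogeneous fiber bundle over $L/G$, and the stabilizer of the fiber through $t$ is $G\times\mathrm{PGL}(M)$. This group is the product of $\mathrm{PGL}(M)$ and the diagonal copy of $G$, which fixes $t$. So the orbit of $t$ meets the fiber in $\mathrm{PGL}(M)t$.

By (b) and Artin's theorem [Ar], $\mathrm{PGL}(M)t$ is closed. By Schur's lemma, the stabilizer of $t$ in $\mathrm{PGL}(M)$ is trivial. Both assertions follow. ∎

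Now let $\dim W=2$ and $\dim U=u\ge4$, and put
$$L:=\mathrm{PGL}(W)\times\mathrm{PGL}(U),\qquad R:=\mathfrak{sl}(W)\otimes\mathfrak{sl}(U).$$
The trace forms give an invariant nondegenerate quadratic form on $R$. So $R\cong R^*$ and $N=\operatorname{Hom}(R,\mathfrak{sl}(M))$.

**Lemma 9.** *Every $L$-module embeds in $\bigoplus_{d\ge2}\mathbb C[R]_d$.*

*Proof.* First we find a point of $R=\operatorname{Hom}(\mathfrak{sl}(W),\mathfrak{sl}(U))$ with closed $L$-orbit and trivial stabilizer. We apply Lemma 8 to the group $\mathrm{PGL}(W)=\mathrm{SO}_3$, the module $\mathfrak{sl}(W)$, the trivial subgroup, and the space $U$.

Condition (b) can be satisfied because $\operatorname{End}U$ is generated by two traceless matrices. For (a), choose $\ell_1,\dots,\ell_u\in\mathfrak{sl}(W)^*$ which span this space, have sum zero, and have pairwise distinct squared lengths. This is possible since $u\ge4$. For $t=\operatorname{diag}(\ell_1,\dots,\ell_u)$ we have $\delta(t)=\prod(1-\ell_i)$.

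An element of $\mathrm{SO}_3$ fixing this polynomial permutes the $\ell_i$ and preserves their lengths, so it is trivial. The orbit of the tuple $(\ell_i)$ is closed, since the tuple contains a basis and $\mathrm{SO}_3$ is closed in the space of matrices. The map $(\ell_i)\mapsto\prod(1-\ell_i)$ is finite, because its homogeneous components of positive degree vanish simultaneously only at $0$. So the orbit of $\delta(t)$ is closed too.

Restriction to the closed free orbit thus obtained maps $\mathbb C[R]$ onto $\mathbb C[L]$. Hence every simple $L$-module occurs in some $\mathbb C[R]_d$. Multiplying by powers of the quadratic form, we can place any finite list of simple modules in distinct degrees $\ge2$. ∎

*Proof of Proposition 3.* Let $U_0$ be the sum of a faithful $G$-module defined over $k$ and a trivial line. Put $U:=U_0\otimes\mathbb C^4$, with trivial action on the second factor. Then $G$ embeds in $L$. Also $\dim R^G\ge2$, since $R^G\supseteq\mathfrak{sl}(W)\otimes\mathfrak{sl}_4$.

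As $G$ is reductive, $L/G$ is affine, and so it is a closed orbit in some $L$-module. By Lemma 9, there is a polynomial $f\in\mathbb C[R]$ with closed $L$-orbit and stabilizer $G$, and with no terms of degree $\le1$.

Every $G$-module is a submodule of some $L$-module. So by Lemma 9 we can choose $n\ge\deg f$ such that
$$M_0:=\bigoplus_{d=0}^{n-1}\operatorname{Sym}^dR\quad\text{contains the $G$-module}\quad\mathbb C\oplus V\oplus\mathfrak{sl}(W)\oplus\mathfrak{sl}(U).\tag{5.1}$$
Put $M:=M_0\otimes\mathbb C^q$, with $q\ge u^5$ and trivial action on the second factor. The module $M$ is defined over $k$, and (3.1) holds.

We shall show that (i) and (ii) each hold on a dense Zariski open subset of $N^G$, and that (iii) holds everywhere on $N^G$. This suffices, because the $k$-rational points are Zariski dense in $N^G$.

*Property* (i). This property is open, so we need only one example. First replace $U,M$ by $\mathbb C^4,\mathbb C^q$. The expression in (4.1) is then a bilinear map $\mathbb C^8\times\mathbb C^{2q}\to\mathbb C^{4q}$.

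Bilinear maps of this format without zero divisors exist: use multiplication of polynomials in one variable, noting that $8+2q-1\le4q$. They form an open set which is stable under the three general linear groups. Since $N$ is a complement of (4.2), the translates of $\beta_0+N$ are dense in the space of bilinear maps. Hence there is a tensor $t_1\in\mathfrak{sl}(W)\otimes\mathfrak{sl}_4\otimes\mathfrak{sl}_q$ satisfying (4.1).

Tensor $t_1$ with the identity operators of $U_0$ and $M_0$. This gives an element of $N^G$, and we check that it still satisfies (4.1). Take nonzero
$$\varphi\in U_0\otimes\operatorname{Hom}(W,\mathbb C^4),\qquad x\in M_0^*\otimes\operatorname{Hom}(\mathbb C^q,W).$$
Choose linear forms on $U_0$ and on $M_0^*$ whose contractions with $\varphi$ and $x$ are nonzero. Contracting the expression in (4.1) with these two forms gives a nonzero value of the bilinear map of $t_1$.

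*Property* (ii). We verify the hypotheses of Lemma 8.

For (a) we use an equivariant form of the companion matrix. Let $\tilde f$ be the $G$-invariant linear form on $\operatorname{Sym}R$ such that $\tilde f(s^d)=f_d(s)$, where $f_d$ is the component of $f$ of degree $d$. For $s\in R$, let $\sigma(s)$ be multiplication by $s$ in the truncated symmetric algebra $M_0$. Define
$$\tau(s)z:=\sigma(s)z-\tilde f(sz)\cdot1,\qquad z\in M_0,$$
where the product $sz$ is taken in $\operatorname{Sym}R$.

The map $\tau$ is linear in $s$ and $G$-equivariant, and $\operatorname{tr}\tau(s)=-f_1(s)=0$. The operator $\sigma(s)$ is nilpotent, and $(1-\sigma(s))^{-1}1=\sum_{d<n}s^d$. So the formula for the determinant of a rank one perturbation gives
$$\det(1-\tau(s))=1+\sum_{d<n}\tilde f(s^{d+1})=1+f(s).$$
Extend $\tau$ by zero from one copy of $M_0$ to $M$. The resulting element of $N^G$ satisfies (a).

For (b), form the graph whose vertices are the isomorphism classes of simple $G$-submodules of $M$. Join $V_i$ to $V_j$ if $\operatorname{Hom}_G(R\otimes V_i,V_j)\ne0$. This relation is symmetric, since $R\cong R^*$. The graph is connected, since $\operatorname{Sym}^{d+1}R$ is a quotient of $R\otimes\operatorname{Sym}^dR$.

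Each of the following conditions holds on a nonempty open subset of $N^G$:

1. $t(R^G)$ generates the unital algebra $\operatorname{End}_G(M)$. (A complex semisimple algebra has two generators, and they can be taken traceless on $M$.)
2. For every two distinct adjacent vertices, the component of $t$ from the isotypic part of the first to that of the second is nonzero.

Let $t$ satisfy both conditions, and let $\mathcal A$ be the unital algebra generated by $t(R)$. It is $G$-stable. By condition 1, a $G$-stable $\mathcal A$-submodule of $M$ is a sum of isotypic parts. By condition 2, it is therefore $0$ or $M$.

Let $e\in\mathcal A$ be the $G$-equivariant projector onto $M^G\ne0$. The largest $\mathcal A$-submodule contained in $\ker e$ is $G$-stable, so it is zero. Hence a nonzero $\mathcal A$-submodule $M'$ satisfies $eM'\ne0$. By condition 1, it then contains $M^G$. So it contains the nonzero $G$-stable submodule $\mathcal AM^G$, which is $M$. This proves (b).

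*Property* (iii). By (5.1), $\mathfrak{sl}(M)$ contains $V\oplus\mathfrak{sl}(W)\oplus\mathfrak{sl}(U)$. Since $\dim R^G\ge2$, the module $N$ contains two copies of $\mathfrak{sl}(M)$. So it contains $V\oplus\mathfrak h$. As $\mathfrak ht$ is a quotient of $\mathfrak h$, the claim follows by complete reducibility. ∎

## 6. Proofs of theorems

*Proof of Theorem 3.* Take $U$, $M$ and $t$ from Proposition 3. Multiplying $t$ by a nonzero scalar preserves properties (ii) and (iii) of that proposition. It preserves (i) for all but finitely many scalars. So, after multiplying by a small rational number, we may assume that $t\in O_N$.

Let $N'$ be a $G$-stable complement of $\mathfrak ht$ in $N$, defined over $k$. The injective maps form a nonempty Zariski open subset of $\operatorname{Hom}_G(V,N')$. Hence we may regard $V$ as a submodule of $N'$ defined over $k$. Put
$$X(v):=X_{t+v},\qquad v\in V.$$
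This is a $G$-equivariant family defined over $k$.

Apply (L1) to the action of $H$ on $N$ and the map $N'\to N$, $v\mapsto t+v$. We obtain a saturated neighborhood $O$ of $0$ in $V$, which we shrink so that, for all $v,v'\in O$:

- $t+v$ is nondegenerate and lies in $O_N$;
- for $h\in H$, we have $h(t+v)=t+v'$ if and only if $h\in G$ and $hv=v'$;
- $H(t+v)$ is closed if and only if $Gv$ is closed.

By Section 2 and Proposition 2, the family is smooth over $O$, and statements (i) and (ii) hold. If $Gv$ is closed, then $X(v)$ is K-polystable by Proposition 2(iii).

Suppose that $Gv$ is not closed. By the Hilbert–Mumford theorem, some one-parameter subgroup of $G$ takes $v$ to a limit $v_0\notin Gv$. Since $O$ is saturated, $v_0\in O$. This gives a special test configuration of $X(v)$ with K-semistable central fiber $X(v_0)$. By (ii), $X(v_0)\not\cong X(v)$. So $X(v)$ is not K-polystable, by (K4). Statement (iii) now follows from (K1). ∎

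*Proof of Theorem 1.* Take $k=\mathbb C$ and $V=0$ in Theorem 3. ∎

*Proof of the Corollary.* The automorphism group of a K-polystable Fano variety is reductive [ABHX]. A K-polystable Fano variety is K-stable exactly when its automorphism group is finite [BX], [Xu]. So only the existence statements for the semistable and polystable cases need proof.

The group $J$ is defined over a finitely generated subfield of $k$, and this subfield embeds in $\mathbb C$. Geometric K-semistability and K-polystability are unaffected by field extension [Zh]. We may therefore assume that $k\subseteq\mathbb C$.

If $J$ is reductive, apply Theorem 3 with $G=J$ and $V=0$. In general, by [GP, Proposition 10], $J$ is the stabilizer of a $k$-rational vector $v$ in a module $V$ over $G=\mathrm{GL}_1\times\mathrm{GL}_n$, defined over $k$. Multiply $v$ by a small nonzero rational number so that $v\in O$, and take $X(v)$.

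In both cases we obtain a $k$-homomorphism from $J$ to the automorphism group which is bijective on complex points. In characteristic zero, such a homomorphism is an isomorphism. ∎

*Proof of Theorem 2.* Let $K$ be a compact Lie group. Its complexification $G$ is reductive and has $K$ as a maximal compact subgroup. Take $t$ from Proposition 3 with $k=\mathbb C$ and $V=0$.

Fix bases of $W,U,M$. They define a complex conjugation on $N$, and $X_{\bar t}$ is the complex conjugate of $X_t$. The orbit $Ht$ is closed and different from $\{0\}$. Hence there is a homogeneous $H$-invariant polynomial $j$ of positive degree, with real coefficients, such that $j(t)\ne0$.

Replace $t$ by a suitable small complex multiple. We can then assume that $t$ and $\bar t$ are nondegenerate, that both lie in $O_N$, and that $j(t)\notin\mathbb R$. Then $j(\bar t)\ne j(t)$, so $\bar t\notin Ht$. By Proposition 2, the manifold $X:=X_t$ is K-polystable, has $\operatorname{Aut}(X)=G$, and has no antiholomorphic automorphisms.

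Give $X$ a Kähler–Einstein metric, with Kähler form $\omega$. It is a closed simply connected Einstein manifold of positive scalar curvature. We compute its isometry group.

First, $X$ is irreducible as a Riemannian manifold. Otherwise the de Rham decomposition would give a holomorphic splitting $X=X_1\times X_2$ into Fano manifolds of positive dimension. Since the Picard number is $2$, the two projections would be the contractions of the two rays of the nef cone. These contractions map $X$ onto $\mathbb P(E)$ and $\mathbb P(F)$. We would get $\dim X=\dim\mathbb P(E)+\dim\mathbb P(F)$, which is false.

A parallel real $2$-form on $X$ is harmonic, and so has type $(1,1)$, because $H^2(X,\mathcal O)=0$. It thus corresponds to a parallel symmetric endomorphism of the tangent bundle. By irreducibility, this endomorphism is scalar. Hence every isometry takes $\omega$ to $\pm\omega$, and so is holomorphic or antiholomorphic. The second case has been excluded.

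Finally, the holomorphic isometries contain a maximal compact subgroup of the identity component of $\operatorname{Aut}(X)$ [Ma]. They meet every component of $\operatorname{Aut}(X)$, because the Kähler–Einstein metric is unique up to the identity component [BM]. So they form a maximal compact subgroup of $G$, and this subgroup is conjugate to $K$. ∎
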